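\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,microtype,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[Critical Unconditional Uniqueness for NLS on $\T^d$]
{Unconditional Uniqueness for the Energy-critical Nonlinear Schr\"odinger
Equation on $\T^d$ for All $d\geq 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the energy-critical NLS on a rectangular torus
$\T^d$ are unique in $C_tH^1_x$, for both signs and every $d\geq3$. This was
known for $d=3,4$, where the nonlinearity is a polynomial. The proof gives
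unconditional uniqueness at the scaling regularity for a range of real powers,
including all $|u|^au$ with $a>2$ on $\T^3$. It shows directly that each
solution obeys Strichartz estimates, by measuring frequency $N$ on time
intervals of length $\lambda N^{-2}$ and inducting on $\lambda$. In the
defocusing energy-critical case we deduce, using the known global theory, that
a weak solution whose energy is finite at all but countably many times is the
strong solution. We also prove uniqueness for the cubic NLS in
$H^{1/3}(\T^2)$, the largest space $H^s(\T^2)$ on which the nonlinearity is
integrable.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\geq3$ and let $\T^d$ be a rectangular torus, rational or not. The
nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{eq:ec}
i\partial_tu=-\Delta u\pm|u|^{\frac4{d-2}}u\quad\text{in }[0,T]\times\T^d,
\qquad u(0)=u_0,
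\end{equation}
is energy-critical: the scaling symmetry of its Euclidean counterpart preserves
the $\dot H^1$ norm. For $d=3,4$, well-posedness in $H^1$ was developed in
\cite{HTT,HTT2,IP,KV,Yue}. For $d\geq5$ the nonlinearity is not a polynomial.
There the local theory is due to Kwak and Kwon \cite{KK}, and the defocusing
global theory to Kwak \cite{Kwak}. These works give uniqueness within auxiliary
space-time classes. Our main result removes that restriction.

\begin{theorem}\label{thm:main}
Let $d\geq3$. For either sign and any $u_0\in H^1(\T^d)$, problem
\eqref{eq:ec} has at most one solution in $C([0,T];H^1(\T^d))$.
\end{theorem}

Neither the particular power nor the Hamiltonian structure enters the proof.
Let $a>0$, and let $F:\C\to\C$ be smooth in the real sense away from $0$ and
positively homogeneous of degree $1+a$, for example $F(z)=\pm|z|^az$. Consider
\begin{equation}\label{eq:nls}
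i\partial_tu=-\Delta u+F(u),\qquad\text{with critical exponent }\
s=\frac d2-\frac2a.
\end{equation}
A \emph{weak solution} on a compact interval $J$ is a distributional solution
$u\in L^{1+a}(J\times\T^d)$. Its spatial Fourier coefficients are absolutely
continuous after a modification on a null set of times. We always use this
representative, so that $u(t)$ is a well-defined distribution for every
$t\in J$.

\begin{theorem}\label{thm:general}
Let $d\geq3$, and suppose that
\begin{gather}
s>\frac d{d+3}\quad\text{and}\quad(1+a)s>\frac{d+4}{d+2},\label{eq:H1}\\
s<1+a\quad\text{or}\quad F\text{ is a polynomial in }z,\bar z.\label{eq:H2}
\end{gather}
Then two solutions of \eqref{eq:nls} in $C([0,T];H^s(\T^d))$ which agree at one
time agree on $[0,T]$.
\end{theorem}

Condition \eqref{eq:H1} holds whenever $s\geq\frac d{d+2}$, so Theorem
\ref{thm:main} is the case $s=1$. The inequality $s<1+a$ is the one under which
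local well-posedness is proved in \cite{KK}, and it is automatic for $d\leq7$.
On $\T^4$ the theorem covers all $a>\frac75$. On $\T^3$ it covers all $a>2$,
while for $a<2$ the space $H^s(\T^3)$ is not contained in $L^{1+a}$. We do not
treat the small positive $s$ excluded by \eqref{eq:H1} when $d\geq4$, or the
non-polynomial cases with $s\geq1+a$, which occur when $d\geq8$.

For the defocusing sign in \eqref{eq:ec}, neither continuity nor boundedness in
$H^1$ has to be assumed.

\begin{theorem}\label{thm:weak}
Let $d\geq3$, and let $u$ be a weak solution of \eqref{eq:ec} with the $+$ sign
such that $u(t)\in H^1$ for all but countably many $t\in[0,T]$. Then
$u\in C([0,T];H^1)$. In particular, solutions of the defocusing problem are
unique in $L^\infty([0,T];H^1)$.
\end{theorem}

Theorem \ref{thm:weak} uses the global existence theorem of \cite{Kwak}. Our
other results use no existence theory.

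The study of unconditional uniqueness for NLS goes back to Kato \cite{Kato}. On
$\R^d$, the energy-critical case follows from the endpoint Strichartz estimate
(see \cite[\S16]{CKSTT}), which is not available on the torus. At subcritical
regularity, periodic results were obtained by Guo, Kwon and Oh \cite{GKO} and
Kishimoto \cite{Kis} through normal forms, and by Herr and Sohinger \cite{HS}
through the Gross-Pitaevskii hierarchy.

The critical periodic problem was first solved by X.~Chen and Holmer, for the
quintic equation on $\T^3$ \cite{CH19} and then for the cubic equation on
$\T^4$ \cite{CH22}. The latter paper is our starting point. Their hierarchy
method was carried over to the energy-supercritical cubic and quintic equations
by X.~Chen, Shen and Zhang \cite{CSZ}, and to the quadratic equation by Shen
\cite{Shen}.

Two papers from 2026 dispense with the hierarchy and are closest to ours. Luo
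and Zheng \cite{LZ} settled the cubic equation in $H^{1/2}(\T^3)$, which is the
endpoint $a=2$ missing from Theorem \ref{thm:general}. As we do, they begin by
proving a space-time bound for an arbitrary solution. X.~Chen, Holmer and Shen
\cite{CHS} proved uniqueness in $L^\infty_tH^1_x$ for the defocusing equation
\eqref{eq:ec} with $d=3,4$. They also point out that their local argument
applies to other powers whenever the corresponding nonlinear estimates are
available. Both papers compare the given solution with the strong flow and use
a Lipschitz bound for that flow in $H^{-s}$.

All of these critical theorems concern polynomial nonlinearities, and there are
obstacles to extending their proofs. The hierarchy requires a multilinear
expansion. The $H^{-s}$ bound is dual to a Lipschitz bound in $H^s$, and the
flow of \eqref{eq:ec} is not Lipschitz in $H^1$ when $d\geq7$
\cite[Theorem 1.3]{KK}. To our knowledge, Theorems \ref{thm:main} and
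\ref{thm:weak} are new for every $d\geq5$, and Theorem \ref{thm:general} is new
for every non-polynomial $F$. For $d=3,4$, Theorem \ref{thm:weak} weakens the
boundedness hypothesis of \cite{CHS}.

In Appendix \ref{sec:T2} the same method gives uniqueness for the cubic NLS in
$H^{1/3}(\T^2)$, where \cite{Kis} requires regularity above $\frac25$.
Kishimoto \cite[\S1]{Kis} conjectured unconditional uniqueness for the
nonlinearity $|u|^{2k}u$ on the square torus down to the regularity
\[
\max\Big\{\frac d2-\frac1k,\ \frac{d(2k-1)}{2(2k+1)}\Big\},
\]
endpoint included. Theorems \ref{thm:general} and \ref{thm:T2} contain all the
cases not treated in \cite{GKO,Kis,LZ}. Thus the conjecture holds, with the
focusing or the defocusing sign, for all $d,k\geq1$.

\subsection{Outline of the Proof of Theorem \ref{thm:main}}

We show that a solution in $C_tH^s_x$ has a small critical Strichartz norm on
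short time intervals. An $L^2$ estimate for the difference of two solutions then
gives uniqueness. The usual continuity argument cannot be started, because the
Strichartz norm is not known to be finite on any interval.

We therefore measure the piece $u_N$ at frequency $N$ only on intervals of
length $\lambda N^{-2}$. The resulting quantity $A(\lambda)$ is finite by
Bernstein's inequality, and $A(2\lambda)\leq2A(\lambda)$. Moreover $A(1)$ is
small, since the high frequencies of $u$ are small uniformly in time. This is
the frequency localization used in \cite{CH19,CH22}. The main step is an
inequality
\[
A(\lambda)\lesssim\eta+A(\lambda)^{p-1},\qquad p>2,
\]
with $\eta$ small and a constant independent of $\lambda$. It lets us double
$\lambda$ indefinitely. On an interval adapted to $N$, a frequency $M>N$ has to
be summed over $(M/N)^2$ subintervals. This loss is affordable provided $u_M$ is
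placed in a space $L^\rho_x$ with $\rho$ below the Sobolev exponent $ad/2$.

To prove the inequality we write $P_NF(u)=F'(u_{\leq N})u_N+\mathcal R_N$. The
first term is handled in \S\ref{sec:UV} by an estimate for rough potentials. It
is a variant of the bilinear estimate of Kwak and Kwon \cite{KK}, and we prove
it with the slab decomposition of Herr, Tataru and Tzvetkov \cite{HTT}. In
\S\ref{sec:setup} we state the required bounds on $F'(u_{\leq N})$ and
$\mathcal R_N$ and deduce the three theorems. In \S\ref{sec:local} we attach to
each point of space-time a frequency $\Lambda(t,x)$ above which the solution is
regular at that point. This reduces the nonlinear bounds to pointwise calculus,
which is carried out in \S\ref{sec:actual}.

Several of these devices have a history. Frequency-dependent time intervals
appear in \cite{BGT,KT,IKT}, and our induction is similar in spirit to Dodson's
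long-time Strichartz estimates \cite{Dod}. The linearization is Bony's
\cite{Bony}, and was used on tori in \cite{Lee,KK}. The use of $\Lambda$ is a
form of Hedberg's pointwise optimization \cite{Hed}. What we add is the
induction on $\lambda$ as a way to obtain critical space-time bounds for an
arbitrary solution, together with nonlinear estimates that are uniform in
$\lambda$.

\section{A Potential Estimate in the $U$-$V$ Spaces}\label{sec:UV}

The letters $M,N,R$ denote numbers in $\{1,2,4,\dots\}$. In any dimension,
$\varphi$ is a smooth, radial, nonincreasing function equal to $1$ on the unit
ball and to $0$ outside the ball of radius $2$. Let $P_{\leq N}$ have symbol
$\varphi(\xi/N)$, let $P_1=P_{\leq1}$, and let $P_N=P_{\leq N}-P_{\leq N/2}$
for $N\geq2$. We write $u_N=P_Nu$, $u_{\leq N}=P_{\leq N}u$ and
$u_{>N}=u-u_{\leq N}$. For $N\geq2$,
\begin{equation}\label{eq:kernel}
P_Nf(x)=\int_{\R^d}K(y)f(x+y/N)\,dy,
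\end{equation}
where $K$ is a real Schwartz function whose Fourier transform vanishes near
$0$. For a set $S$ of frequencies, $P_S$ is the sharp projection. We abbreviate
$L^q(I\times\T^d)$ to $L^q(I)$ and put
\[
D=d+2,\qquad p_0=\frac{2D}d.
\]

Let $V^2$ be the space of right-continuous functions on $\R$ which vanish at
$-\infty$, normed by their $2$-variation. We use the space $Y=Y^0$ of
\cite{HTT}:
\[
\|w\|_Y^2=\sum_\xi\big\|e^{it|\xi|^2}\hat w(t,\xi)\big\|_{V^2_t}^2,\qquad
\|w\|_{Y(I)}=\|\one_{[t_0,t_1)}w\|_Y\quad\text{for }I=[t_0,t_1].
\]
By a \emph{test function on $I$} we mean an element of $Y$ which vanishes
outside $I$ and has finitely many nonzero Fourier coefficients.

\begin{lemma}\label{lem:Y}
Let $d\geq2$ and $I=[t_0,t_1]$ with $|I|\leq1$.
\begin{enumerate}
\item[(a)] $\|w\|_{L^\infty_tL^2_x}\lesssim\|w\|_Y$, and
$\sum_j\|P_{S_j}w\|_Y^2\lesssim\|w\|_Y^2$ if the sets $S_j$ have bounded
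overlap.
\item[(b)] If $(i\partial_t+\Delta)w=f\in L^1(I)$, then
\[
\|w\|_{Y(I)}\lesssim\|w(t_0)\|_{L^2}+\sup_g\Big|\iint f\bar g\,dx\,dt\Big|,
\]
where $g$ ranges over the test functions on $I$ with $\|g\|_Y\leq1$.
\item[(c)] If $Q$ is a cube of side $O(R)$ with arbitrary center and
$p_0<q\leq\infty$, then
\[
\|P_Qw\|_{L^q(I)}\lesssim R^{\frac d2-\frac Dq}\|P_Qw\|_{Y(I)}.
\]
\item[(d)] $\|w-e^{i\tau\Delta}w(\cdot-\tau)\|_{L^2(\R)}
\lesssim|\tau|^{1/2}\|w\|_Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard \cite{HHK,HTT,KV}. Part (a) is immediate. For (b),
choose finitely many $\xi$ and a partition of $I$ for each. Let $c_{\xi,k}$ be
the increments of $e^{it|\xi|^2}\hat w(t,\xi)$. Test against the function for
which $e^{it|\xi|^2}\hat g(t,\xi)$ equals $c_{\xi,k}$ on the $k$-th interval.
Its $Y$ norm is $O(\|c\|_{\ell^2})$, and the pairing has modulus comparable to
$\|c\|_{\ell^2}^2$. For $q<\infty$, (c) is the scale-invariant Strichartz
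estimate \cite{Bou,BD,KV}
\[
\|e^{it\Delta}P_{\leq R}f\|_{L^q([0,1])}\lesssim R^{\frac d2-\frac Dq}\|f\|_{L^2},
\]
combined with Galilean invariance and the embedding $Y\subset U^q_\Delta$
\cite{HHK,HTT}. For $q=\infty$ it is Cauchy-Schwarz. Part (d) follows from the
scalar inequality $\|f-f(\cdot-\tau)\|_{L^2}^2\leq|\tau|\|f\|_{V^2}^2$.
\end{proof}

Given a small $\sigma>0$, define $p>p_0$ and $r$ by
\begin{equation}\label{eq:pr}
\frac Dp=\frac d2-\sigma,\qquad\frac1r=1-\frac2p,\qquad\text{so that}\quad
\frac Dr=2+2\sigma.
\end{equation}
For a function $V$ on $\R\times\T^d$, let
\[
[V]=\|V\|_{L^r(\R)}+\sup_R\ \sup_{|\tau|\leq R^{-2},\,|y|\leq R^{-1}}
R^{2\sigma}\|V(\cdot+\tau,\cdot+y)-V\|_{L^r(\R)}.
\]

\begin{lemma}\label{lem:pot}
If $|I|\leq1$ and $w,g$ are test functions on $I$, then
\[
\Big|\iint Vw\bar g\Big|+\Big|\iint Vwg\Big|\lesssim[V]\,\|w\|_Y\|g\|_Y.
\]
\end{lemma}

\begin{proof}
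Assume $[V]=1$, and let $\tilde g$ stand for $g$ or $\bar g$. Let $\Pi_R$ be the
space-time multiplier with symbol $\varphi(\tau/R^2)\varphi(\xi/R)$. Put
$V_1=\Pi_1V$ and $V_R=(\Pi_R-\Pi_{R/2})V$ for $R\geq2$. A translation by
$(\tau,y)$ changes $V$ by $O((|\tau|^{1/2}+|y|)^{2\sigma})$ in $L^r$. Hence
$V=\sum_RV_R$ with $\|V_R\|_{L^r}\lesssim R^{-2\sigma}$. We have to sum
\[
\mathcal I=\Big|\iint V_R\,w_N\,\tilde g_{N'}\Big|
\]
over $R,N,N'$. Fix a large constant $C_0$.

\emph{Case A: $\max(N,N')\leq C_0R$.} H\"older's inequality and Lemma
\ref{lem:Y}(c) give
$\mathcal I\lesssim(NN'/R^2)^\sigma\|w_N\|_Y\|g_{N'}\|_Y$. Summation in $R$
leaves the factor $\min(N/N',N'/N)^\sigma$, and Schur's test applies.

\emph{Case B: $\max(N,N')>C_0R$.} Now $\mathcal I=0$ unless $N\sim N'$. It is
enough to prove, for some $\delta>0$, that
\begin{equation}\label{eq:gain}
\mathcal I\lesssim\Big(\frac RN+\frac1R\Big)^\delta\|w_N\|_Y\|g_{N'}\|_Y,
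\end{equation}
because the first factor has a bounded sum over $R\leq N$.

Tile frequency space by cubes $Q$ of side $R$. The function $P_Qw_N$ interacts
only with $P_{Q'}g_{N'}$, where $Q'$ is the concentric cube $5Q$ if
$\tilde g=\bar g$, and its reflection in the origin if $\tilde g=g$. Put
$\nu=(R/N)^{1/2}$ and $L=R^2/\nu$, and define
\[
S_Lw(t)=\int L\check\varphi(L\tau)\,e^{i\tau\Delta}w(t-\tau)\,d\tau.
\]
The space-time spectrum of $S_Lw$ lies in $|\tau+|\xi|^2|\leq2L$. Each function
$e^{i\tau\Delta}w(\cdot-\tau)$ is supported in a translate of $I$ and has the
same $Y$ norm as $w$. By Minkowski's inequality, the bounds of Lemma
\ref{lem:Y}(c) therefore hold for $S_Lw$ on all of $\R\times\T^d$. Lemma
\ref{lem:Y}(d) bounds $1-S_L$ from $Y$ to $L^2$ by $O(L^{-1/2})$. Interpolating
with the $L^\infty$ bound,
\[
\|(1-S_L)P_Qw_N\|_{L^p}\lesssim L^{-\frac1p}R^{\frac d2-\frac dp}\|P_Qw_N\|_Y
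=\nu^{\frac1p}R^\sigma\|P_Qw_N\|_Y.
\]
The same holds for $P_{Q'}g_{N'}$. By H\"older's inequality and Cauchy-Schwarz
in $Q$, all terms containing a factor $1-S_L$ satisfy \eqref{eq:gain}.

It remains to treat $S_LP_Qw_N$ and $S_LP_{Q'}g_{N'}$. Let $\xi,\xi'$ be
interacting frequencies of these functions. If $\tilde g=g$, then
$|\xi|^2+|\xi'|^2\leq6L=6\nu^3N^2$, which is impossible for large $C_0$. If
$\tilde g=\bar g$, then $||\xi|^2-|\xi'|^2|\leq6L$. The center $\xi_Q$ of $Q$
has size $\sim N$, and
$|\xi|^2-|\xi'|^2=2\xi_Q\cdot(\xi-\xi')+O(R^2)$. So the component of $\xi-\xi'$
along $\xi_Q$ is $O(L/N)=O(\nu R)$.

Cut $Q$ and $Q'$ into slabs $S$ orthogonal to $\xi_Q$, of thickness
$W=\max(1,\nu R)$. Each slab interacts with $O(1)$ others and contains
$O(WR^{d-1})$ lattice points. Thus
$\|P_Sw\|_{L^\infty}\lesssim(W/R)^{1/2}R^{d/2}\|P_Sw\|_Y$. Interpolation with
Lemma \ref{lem:Y}(c) at an exponent in $(p_0,p)$ gives, for some $\delta'>0$,
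\[
\|S_LP_Sw_N\|_{L^p}\lesssim(W/R)^{\delta'}R^\sigma\|P_Sw_N\|_Y,
\]
and likewise for $g$. H\"older's inequality and Cauchy-Schwarz over slabs and
cubes now yield \eqref{eq:gain}.
\end{proof}

The real differential $F'(z)$ acts by $F'(z)w=F_z(z)w+F_{\bar z}(z)\bar w$. We
apply Lemma \ref{lem:pot} to such real-linear potentials one coefficient at a
time.

\section{Uniqueness and the Proof of the Main Theorems - Set Up}
\label{sec:setup}

Until the appendix we assume $d\geq3$, \eqref{eq:H1} and \eqref{eq:H2}. We prove
the following statement. It extends the threshold criterion of
\cite[Corollary 3.2]{CH22}, and needs no summability over frequencies.

\begin{theorem}\label{thm:threshold}
For each $E\geq1$ there is $\eta=\eta(E)\in(0,1)$ with the following property.
Let $u,v$ be weak solutions of \eqref{eq:nls} on $[0,T]$. Suppose that $u$
satisfies
\begin{alignat}{2}
\sup_tN^s\|u_N(t)\|_{L^2}&\leq E&\qquad&\text{for all }N,\label{eq:E}\\
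\sup_tN^s\|u_N(t)\|_{L^2}&\leq\eta&&\text{for all }N>N_0,\label{eq:eta}
\end{alignat}
for some $N_0\geq1$, and that $v$ satisfies the same bounds. If $u$ and $v$
agree at one time, then $u=v$.
\end{theorem}

A solution in $C([0,T];H^s)$ has compact range in $H^s$. It therefore satisfies
\eqref{eq:E} for some $E$, and \eqref{eq:eta} for any given $\eta$ once $N_0$ is
large. Thus Theorems \ref{thm:main} and \ref{thm:general} follow from Theorem
\ref{thm:threshold}.

We put
\[
\beta=\frac2a=\frac d2-s,\qquad p_c=\frac d\beta,\qquad a_1=\min(a,1),\qquad
\gamma=s-2\sigma,\qquad\gamma_1=\min(\gamma,1).
\]
By \eqref{eq:H1} we have $s>\max(0,2-\frac d2)$, which is equivalent to
\begin{equation}\label{eq:pc}
p_c>\max(2,1+a).
\end{equation}
The number $\sigma$ in \eqref{eq:pr} depends only on $d$ and $a$. It is chosen
so that
\begin{equation}\label{eq:sigma}
\gamma>\frac s2,\qquad\gamma\notin\Z,\qquad\sigma<\frac2d,\qquad
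2\sigma<\frac{a_1s}D,
\end{equation}
and so that finitely many further strict inequalities, which are checked at
$\sigma=0$ in \S\ref{sec:actual}, remain true. Implicit constants may depend on
the torus, $F$ and $E$. They never depend on frequencies, time intervals,
$\eta$, or the parameters $A$ and $\lambda$ below.

The nonlinear analysis is contained in two propositions. In both, $|I|\leq1$,
$0\leq A\leq1$, and $u,v$ are weak solutions on $I$ which satisfy \eqref{eq:E}.

\begin{proposition}\label{prop:V}
Let $N$ be dyadic or $\infty$, where $u_{\leq\infty}=u$. Suppose that
\begin{equation}\label{eq:low}
\|u_M\|_{L^p(I)}\leq AM^{\sigma-s}\qquad\text{for all }M\leq N,
\end{equation}
and likewise for $v$. Then, for some $c=c(d,a)>0$ and all $\tau\in[0,1]$,
\[
\big[\one_IF'\big((1-\tau)u_{\leq N}+\tau v_{\leq N}\big)\big]\lesssim A^c.
\]
\end{proposition}

\begin{proposition}\label{prop:R}
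Let $2\leq N<\infty$. Suppose that \eqref{eq:low} holds and that
\begin{equation}\label{eq:high}
\|u_M\|_{L^p(I)}\leq A(M/N)^{2/p}M^{\sigma-s}\qquad\text{for all }M>N.
\end{equation}
Let $\mathcal R_N=P_NF(u)-F'(u_{\leq N})u_N$. Then every test function $g$ on
$I$ with spectrum in $|\xi|\leq2N$ satisfies
\[
\Big|\iint\mathcal R_N\,\bar g\Big|\lesssim A^{p-1}N^{-s}\|g\|_Y.
\]
\end{proposition}

Both are proved in \S\ref{sec:actual}. We first draw the consequences.

\subsection{Proof of Theorem \ref{thm:threshold}}

Let $J\subset[0,T]$ be a compact interval with $|J|\leq\eta^pN_0^{-2}$. For
$\lambda\geq1$ define
\[
A(\lambda)=\sup_N\ \sup_{\substack{I\subset J\\|I|\leq\lambda N^{-2}}}
N^{s-\sigma}\|u_N\|_{L^p(I)},
\]
where $I$ ranges over compact intervals. Bernstein's inequality gives
\[
N^{s-\sigma}\|u_N\|_{L^p(I)}\lesssim(|I|N^2)^{1/p}\sup_tN^s\|u_N(t)\|_{L^2}.
\]
Consequently the frequencies $N\leq N_0$ contribute $O(\eta)$ to $A(\lambda)$
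for every $\lambda$. Using also \eqref{eq:eta}, and bisecting intervals, we get
\begin{equation}\label{eq:start}
A(1)\lesssim\eta,\qquad A(2\lambda)\leq2A(\lambda).
\end{equation}

\emph{Step 1: an estimate uniform in $\lambda$.} Suppose that
$A=A(\lambda)\leq1$. Fix $N\geq2$ and $I\subset J$ with
$|I|\leq\lambda N^{-2}$. Then \eqref{eq:low} holds by definition. For $M>N$,
divide $I$ into $(M/N)^2$ intervals of length at most $\lambda M^{-2}$ and sum
the $p$-th powers. This gives \eqref{eq:high}. Apply Lemma \ref{lem:Y}(b) to
\[
(i\partial_t+\Delta)u_N=P_NF(u)=F'(u_{\leq N})u_N+\mathcal R_N.
\]
Only test functions with spectrum in $|\xi|\leq2N$ are needed. Lemma
\ref{lem:pot}, Proposition \ref{prop:V} with $v=u$, and Proposition
\ref{prop:R} give
\[
\|u_N\|_{Y(I)}\lesssim\sup_t\|u_N(t)\|_{L^2}+A^c\|u_N\|_{Y(I)}+A^{p-1}N^{-s}.
\]
The left side is finite, because $u_N$ has finitely many Fourier coefficients
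and each is absolutely continuous. So there is $A_0=A_0(E)\in(0,1)$ such that
$A(\lambda)\leq A_0$ implies
\begin{equation}\label{eq:YN}
N^s\|u_N\|_{Y(I)}\lesssim\sup_tN^s\|u_N(t)\|_{L^2}+A(\lambda)^{p-1}.
\end{equation}
We use this for $N>N_0$, together with Lemma \ref{lem:Y}(c). For a constant
$C_1=C_1(E)$ we obtain $A(1)\leq C_1\eta$ and
\begin{equation}\label{eq:boot}
A(\lambda)\leq A_0\quad\Longrightarrow\quad
A(\lambda)\leq C_1\eta+C_1A(\lambda)^{p-1}.
\end{equation}

\emph{Step 2: induction on $\lambda$.} Since $p>2$, we may take $\eta$ so small
that $4C_1\eta\leq A_0$ and $(4C_1\eta)^{p-1}\leq\eta$. If
$A(\lambda)\leq2C_1\eta$, then $A(2\lambda)\leq4C_1\eta$ by \eqref{eq:start},
and \eqref{eq:boot} improves this to $A(2\lambda)\leq2C_1\eta$. Hence
$A(\lambda)\leq2C_1\eta$ for all dyadic $\lambda$. Given $N$, we choose
$\lambda=N^2$ and $I=J$, and find
\begin{equation}\label{eq:str}
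\|u_N\|_{L^p(J)}\leq2C_1\eta N^{\sigma-s}\quad(N\geq1),\qquad
\|u_N\|_{Y(J)}\lesssim N^{-s}\quad(N\geq2).
\end{equation}
In particular $\sum_Nu_N$ converges in $L^p(J)$ and in $Y(J)$. All of this
applies to $v$ as well.

\emph{Step 3: the difference.} Suppose that $w=u-v$ vanishes at the left
endpoint of $J$. On $J$ it solves
\[
(i\partial_t+\Delta)w=Vw,\qquad V=\one_J\int_0^1F'((1-\tau)u+\tau v)\,d\tau.
\]
By \eqref{eq:str} and Proposition \ref{prop:V} with $N=\infty$, we have
$[V]\lesssim\eta^c$. Lemma \ref{lem:pot} applies to $w_{\leq N}$, and extends to
$w$ because $w_{\leq N}\to w$ in $L^p(J)$. Lemma \ref{lem:Y}(b) now gives
$\|w\|_{Y(J)}\lesssim\eta^c\|w\|_{Y(J)}<\infty$. If $\eta(E)$ is small, then
$w=0$ on $J$.

The permitted length of $J$ does not depend on its position, so equality
propagates forward up to time $T$. For the backward direction, note that
$\bar u(-t)$ solves \eqref{eq:nls} with the nonlinearity
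$\overline{F(\bar z)}$, which satisfies the same hypotheses. \qed

\subsection{Proof of Theorem \ref{thm:weak}}

We use the following form of global well-posedness for the defocusing equation
\eqref{eq:ec} on rectangular tori with $d\geq3$. See \cite[Theorem 1.2]{Kwak}
for existence and \cite[Theorem 1.1]{KK} for continuous dependence.
\begin{quote}
Each $f\in H^1$ is the initial value of a solution $t\mapsto\Phi_tf$ in
$C(\R;H^1)$, and $\Phi_tg\to f$ in $H^1$ as $(t,g)\to(0,f)$ in $\R\times H^1$.
\end{quote}

Let $\Omega$ be the set of times having a neighborhood in $[0,T]$ on which $u$
is a continuous $H^1$-valued function. Suppose that the closed set
$\Sigma=[0,T]\setminus\Omega$ is not empty. On a component $G$ of $\Omega$,
Theorem \ref{thm:main} identifies $u$ with a trajectory of $\Phi$. Since Fourier
coefficients are continuous, the identification extends to the closure. Thus
\begin{equation}\label{eq:gap}
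u(t)=\Phi_{t-t'}u(t')\qquad\text{for }t,t'\in\overline G.
\end{equation}
In particular $u$ is $H^1$-continuous on $\overline G$, so $\Sigma$ has no
isolated points.

For $f\in H^1$ put $E_f=2\|f\|_{H^1}+1$, and choose $\delta_f>0$ such that
\[
\|\Phi_tg-f\|_{H^1}\leq\tfrac14\eta(E_f)\qquad\text{whenever }
|t|\leq\delta_f,\ \|g-f\|_{H^1}\leq\delta_f.
\]
As $H^1$ is separable, it is covered by countably many of the balls
$B(f,\delta_f)$. The corresponding sets
\[
\Sigma_f=\{t\in\Sigma:\|u(t)-f\|_{H^1}\leq\delta_f\}
\]
are closed by Fatou's lemma. They cover $\Sigma$ up to countably many points,
and each point is nowhere dense in $\Sigma$. By Baire's theorem, one of the
$\Sigma_f$ has an interior point $t_0$ relative to $\Sigma$. Choose a compact
interval $J$, a neighborhood of $t_0$ in $[0,T]$, with $|J|\leq\delta_f$ and
$\Sigma\cap J\subset\Sigma_f$.

If $t\in J\setminus\Sigma$, the component of $\Omega$ containing $t$ has an
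endpoint $t'\in\Sigma\cap J$. If $t\in J\cap\Sigma$, put $t'=t$. In both cases
$u(t)=\Phi_{t-t'}u(t')$, by \eqref{eq:gap}. Hence
\[
\|u(t)-f\|_{H^1}\leq\tfrac14\eta(E_f)\qquad\text{for all }t\in J.
\]
The same bound holds for $v(t)=\Phi_{t-t_0}u(t_0)$. Since
$N\|g_N\|_{L^2}\leq2\|g\|_{H^1}$ and $N\|f_N\|_{L^2}\to0$, both solutions
satisfy \eqref{eq:E} and \eqref{eq:eta} on $J$ with $E=E_f$. Theorem
\ref{thm:threshold} gives $u=v$ on $J$. Then $t_0\in\Omega$, a contradiction.

Finally, a solution in $L^\infty_tH^1_x$ has $u(t)\in H^1$ for every $t$, again
by Fatou's lemma. It is therefore continuous in $H^1$, and Theorem
\ref{thm:main} applies. \qed

\section{The Local Frequency of a Solution}\label{sec:local}

Let $u$ satisfy \eqref{eq:E} and \eqref{eq:low} on $I$, with $N\leq\infty$. Note
that $\sigma-s=\beta-D/p$. By Bernstein's inequality,
\begin{equation}\label{eq:fixed}
\|u_M(t)\|_{L^\rho_x}\lesssim M^{\beta-d/\rho},\qquad2\leq\rho\leq\infty.
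\end{equation}
We can therefore fix $c_0=c_0(E)>0$ so that the averages
\[
\omega_M(t,x)=c_0M^{-\beta}\int_{\R^d}\la y\ra^{-d-1}|u_M(t,x+y/M)|\,dy
\]
are at most $1$. The operator $P_{\leq2M}$ reproduces $u_M$ and has a Schwartz
kernel at scale $1/M$. Hence
\begin{equation}\label{eq:reproduce}
|\nabla^ju_M(t,x+y)|\lesssim_jM^{\beta+j}\la My\ra^{d+1}\omega_M(t,x).
\end{equation}
Put $\kappa=\beta+\gamma=\frac d2-2\sigma$, and define the \emph{local
frequency}
\[
\Lambda(t,x)=\sup_{M\leq N}M\,\omega_M(t,x)^{1/\kappa}.
\]
Then $\Lambda\leq N$, and
\begin{equation}\label{eq:envelope}
\omega_M\leq\min\{1,(\Lambda/M)^\kappa\}\qquad\text{for }M\leq N.
\end{equation}
When $N<\infty$ we also write $\theta=\Lambda/N\in[0,1]$.

\begin{lemma}\label{lem:dist}
For $\mu>0$ and $t\in I$,
\begin{equation}\label{eq:dist}
|\{(t',x)\in I\times\T^d:\Lambda(t',x)>\mu\}|\lesssim A^p\mu^{-D},\qquad
|\{x:\Lambda(t,x)>\mu\}|\lesssim\mu^{-d}.
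\end{equation}
If $N<\infty$, $1\leq\ell<\infty$ and $m\ell>D$, then
\begin{equation}\label{eq:theta}
\|\theta^m\|_{L^\ell(I)}\lesssim(A^pN^{-D})^{1/\ell}.
\end{equation}
\end{lemma}

\begin{proof}
If $\Lambda>\mu$, then $\omega_M>(\mu/M)^\kappa$ for some $M\leq N$, and
necessarily $M>\mu$. Minkowski's inequality gives
$\|\omega_M\|_{L^p(I)}^p\lesssim A^pM^{-D}$ and
$\|\omega_M(t)\|_{L^2}^2\lesssim M^{-d}$. By Chebyshev's inequality, the two
measures are bounded by constant multiples of
\[
\sum_{M>\mu}(M/\mu)^{\kappa p}A^pM^{-D}\qquad\text{and}\qquad
\sum_{M>\mu}(M/\mu)^{2\kappa}M^{-d}.
\]
Since $\kappa p<D$ and $2\kappa<d$, this proves \eqref{eq:dist}. Then
\eqref{eq:theta} follows from
\[
\iint\theta^{m\ell}\lesssim\int_0^N(\mu/N)^{m\ell}A^p\mu^{-D}\,\frac{d\mu}\mu.
\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:point}
We have $|u_{\leq N}|\lesssim\Lambda^\beta$ almost everywhere. If $N<\infty$,
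fix $(t,x)$ and let $f(y)=u_{\leq N}(t,x+y/N)$. With $\Lambda$ and $\theta$
evaluated at $(t,x)$, and for every $j\geq0$,
\begin{equation}\label{eq:f}
|\nabla^jf(y)|\lesssim_j\la y\ra^{d+1}\Lambda^\beta\theta^{\min(j,\gamma)},
\qquad|f(y)-f(0)|\lesssim\la y\ra^{d+2}\Lambda^\beta\theta^{\gamma_1}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows by summing \eqref{eq:reproduce} and
\eqref{eq:envelope}, since $0<\beta<\kappa$. The same two inequalities bound
$\la y\ra^{-d-1}|\nabla^jf(y)|$ by a multiple of
\[
\sum_{M\leq\Lambda}M^\beta(M/N)^j
+\Lambda^\beta\sum_{\Lambda<M\leq N}(\Lambda/M)^\gamma(M/N)^j.
\]
These sums are geometric and $j\neq\gamma$, which gives the first bound in
\eqref{eq:f}. The second follows from the case $j=1$.
\end{proof}

\section{Uniqueness - Actual Estimates}\label{sec:actual}

By homogeneity, $F\in C^1(\C)$ and $|F^{(n)}(z)|\lesssim_n|z|^{1+a-n}$ for
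$z\neq0$. The cases $n=1,2$ imply
\begin{equation}\label{eq:holder}
|F'(z)-F'(z')|\lesssim|z-z'|^{a_1}(|z|+|z'|)^{a-a_1}.
\end{equation}
Indeed, use $n=1$ if $|z-z'|\geq\frac14(|z|+|z'|)$, and otherwise integrate
$F''$ along the segment. We will often use the identity $a\beta=2$.

\subsection{The Potential: Proof of Proposition \ref{prop:V}}

We first obtain time regularity from the equation. By \eqref{eq:pc} we may
choose $\rho$ with $\max(2,1+a)\leq\rho<p_c$. Summing \eqref{eq:fixed} gives
$\|u_{\leq M}\|_{L^\infty_x}\lesssim M^\beta$ and
$\|u_{>M}\|_{L^\rho_x}\lesssim M^{\beta-d/\rho}$. Since
$|F(u)|\lesssim|u_{\leq M}|^{1+a}+|u_{>M}|^{1+a}$, Young's inequality yields
\[
\|P_MF(u)\|_{L^\infty_x}\lesssim
M^{\beta+2}+M^{d(1+a)/\rho}\|u_{>M}\|_{L^\rho_x}^{1+a}\lesssim M^{\beta+2}.
\]
Thus $|\partial_tu_M|\lesssim M^{\beta+2}$. Also
$|\nabla u_M|\lesssim M^{\beta+1}$, and the same bounds hold for $v$.

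Let $U=(1-\tau)u_{\leq N}+\tau v_{\leq N}$, and let $\Lambda$ now denote the
larger of the local frequencies of $u$ and $v$. It still satisfies
\eqref{eq:dist}, and $|F'(U)|\lesssim\Lambda^2$. Fix a translation of size at
most $R^{-2}$ in time and $R^{-1}$ in space. Let $X$ and its translate $X'$ both
lie in $I\times\T^d$, and put $\Lambda_*=\max(\Lambda(X),\Lambda(X'))$. With
$\epsilon=s/D$, we have for $M\leq N$
\begin{align*}
|u_M(X)-u_M(X')|&\lesssim M^\beta\min\{M/R,\,1,\,(\Lambda_*/M)^\kappa\}\\
&\leq M^\beta(M/R)^\epsilon\min\{1,\Lambda_*/M\}^{\kappa(1-\epsilon)}.
\end{align*}
Since $\epsilon(1+\kappa)<s/2<\gamma$, we have
$\kappa(1-\epsilon)>\beta+\epsilon$, and we can sum in $M$. Together with Lemma
\ref{lem:point}, this gives
$|U(X)-U(X')|\lesssim\Lambda_*^\beta\min(1,\Lambda_*/R)^\epsilon$. By
\eqref{eq:holder},
\[
|F'(U(X))-F'(U(X'))|\lesssim\Lambda_*^2\min(1,\Lambda_*/R)^{\epsilon a_1}.
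\]
By \eqref{eq:dist}, the integral over $X$ of the $r$-th power is at most a
multiple of
\begin{equation}\label{eq:interior}
A^p\int_0^\infty\mu^{2r-D}\min(1,\mu/R)^{\epsilon a_1r}\,\frac{d\mu}\mu
\lesssim A^pR^{-2\sigma r}.
\end{equation}
Here we used $2r-D=-2\sigma r$ and $2\sigma<\epsilon a_1$.

We still have to account for the cutoff $\one_I$. Let $I'\subset I$ have measure
at most $2R^{-2}$. By \eqref{eq:pr} and \eqref{eq:sigma}, $d<2r<D$. So the two
bounds in \eqref{eq:dist} give
\begin{equation}\label{eq:layer}
\iint_{I'\times\T^d}|F'(U)|^r\lesssim
\int_0^\infty\mu^{2r}\min\{A^p\mu^{-D},R^{-2}\mu^{-d}\}\frac{d\mu}\mu
\lesssim A^{p(r-\frac d2)}R^{-2\sigma r}.
\end{equation}
This controls the pairs for which exactly one of $X,X'$ lies in $I\times\T^d$.
With $R=1$ and $I'=I$ it also controls $\|F'(U)\|_{L^r(I)}$. The proposition
follows from \eqref{eq:interior} and \eqref{eq:layer}, with
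$c=p(1-\frac d{2r})$. \qed

\subsection{The Remainder: Low Frequencies}

We begin the proof of Proposition \ref{prop:R}. Fix $(t,x)$ and put
\begin{gather*}
f(y)=u_{\leq N}(t,x+y/N),\qquad h(y)=u_{>N}(t,x+y/N),\qquad z=f(0),\\
H(\zeta)=F(\zeta)-F(z)-F'(z)(\zeta-z).
\end{gather*}
The kernel $K$ in \eqref{eq:kernel} is real and has integral zero. Hence
\[
\mathcal R_N(t,x)=\int K\,H(f)\,dy+\int K\,\big(H(f+h)-H(f)\big)\,dy
=:\mathcal R^{\mathrm{lo}}+\mathcal R^{\mathrm{hi}}.
\]

\begin{lemma}\label{lem:lo}
Let $\alpha=\gamma+a_1\gamma_1$ if $F$ is a polynomial, and
$\alpha=\min\{\gamma+a_1\gamma_1,(1+a)\gamma_1\}$ otherwise. Then
$|\mathcal R^{\mathrm{lo}}|\lesssim\Lambda^{\beta+2}\theta^\alpha$.
\end{lemma}

\begin{proof}
If $\Lambda=0$, then $f=0$. Otherwise we divide $f$ by $\Lambda^\beta$. By
homogeneity, it suffices to prove the bound $O(\theta^\alpha)$ when \eqref{eq:f}
holds without the factor $\Lambda^\beta$. We omit fixed powers of $\la y\ra$, as
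they will be integrated against Schwartz functions.

Suppose that $F$ is not a polynomial, and let $\varepsilon=\theta^{\gamma_1}$.
Write $F=F_0+F_1$ with $F_0(\zeta)=\varphi(\zeta/\varepsilon)F(\zeta)$, and split
$H=H_0+H_1$ accordingly. We have $|F_0|\lesssim\varepsilon^{1+a}$,
$|F_0'|\lesssim\varepsilon^a$ and $|f-z|\lesssim\varepsilon$. Therefore
$|H_0(f)|\lesssim\varepsilon^{1+a}\leq\theta^\alpha$.

The function $F_1$ is smooth, and
$|F_1^{(n)}(\zeta)|\lesssim|\zeta|^{1+a-n}\one_{|\zeta|\geq\varepsilon}$
uniformly in $\varepsilon$. In particular it satisfies \eqref{eq:holder}. Fix an
even integer $k\geq\gamma+1$. Since $\hat K$ vanishes near $0$, we can write
$K=\Delta^{k/2}\tilde K$ with $\tilde K$ Schwartz. After integrating by parts,
we need only bound $\nabla^k(H_1(f))$. This is the sum of
\[
(F_1'(f)-F_1'(z))\nabla^kf=O(\theta^{a_1\gamma_1+\gamma})
\]
and of terms
\[
F_1^{(n)}(f)(\nabla^{j_1}f,\dots,\nabla^{j_n}f),\qquad
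n\geq2,\quad j_i\geq1,\quad j_1+\dots+j_n=k.
\]
If $n\leq1+a$, such a term is $O(\theta^{\sum_i\min(j_i,\gamma)})$. The exponent
is at least $\gamma+\gamma_1$: either some $j_i$ exceeds $\gamma$, and another
factor supplies $\gamma_1$, or the exponent equals $k$. If $n>1+a$, the term is
$O(\varepsilon^{1+a-n}\varepsilon^n)$. In all cases we obtain
$O(\theta^\alpha)$.

If $F$ is a polynomial, take $F_0=0$ and $F_1=F$. The terms with $n>1+a$ then
vanish, and the others are estimated as above.
\end{proof}

At $\sigma=0$ we have $\alpha>s$. This is where \eqref{eq:H2} is used, through
the inequality $(1+a)\min(s,1)>s$ in the non-polynomial case. So
$\alpha>s+\sigma$ for small $\sigma$. As $D/p'=\beta+2+s+\sigma$, we may apply
\eqref{eq:theta} with $m=\beta+2+\alpha$ and $\ell=p'$, and find
\[
\|\mathcal R^{\mathrm{lo}}\|_{L^{p'}(I)}\lesssim
N^{\beta+2}(A^pN^{-D})^{1/p'}=A^{p-1}N^{-s-\sigma}.
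\]
Since $\|g\|_{L^p}\lesssim N^\sigma\|g\|_Y$, the term $\mathcal R^{\mathrm{lo}}$
obeys the bound of Proposition \ref{prop:R}.

\subsection{The Remainder: High Frequencies}

By the mean value theorem, \eqref{eq:holder} and \eqref{eq:f},
\[
|H(f+h)-H(f)|\lesssim\la y\ra^C|h|\,
(|h|+\Lambda^\beta\theta^{\gamma_1})^{a_1}(|h|+\Lambda^\beta)^{a-a_1}.
\]
We distinguish $|h|\geq\Lambda^\beta$ from $|h|<\Lambda^\beta$. Apart from the
power of $\la y\ra$, the right side is then at most a multiple of
\[
|h|^{1+a}+|h|\Lambda^2\theta^{a_1\gamma_1}+\one_{a>1}|h|^2\Lambda^{2-\beta}.
\]
Therefore $|\mathcal R^{\mathrm{hi}}|\lesssim\sum G_{b,m}$, where
\[
G_{b,m}(t,x)=N^{\beta(1+a-b)}\,\theta(t,x)^m
\int_{\R^d}\la y\ra^{-d-1}|u_{>N}(t,x+y/N)|^b\,dy
\]
and $(b,m)$ runs through
\begin{equation}\label{eq:list}
(1+a,\,0),\qquad(1,\,2+a_1\gamma_1),\qquad\text{and, if }a>1,\quad(2,\,2-\beta).
\end{equation}

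Define $\rho$ and $q$ by
\[
\frac1\rho=\max\Big\{\frac1p,\ \frac1{p_c}+\sigma\Big\},\qquad
\frac1\rho=\frac1q+\frac12\Big(1-\frac pq\Big).
\]
For small $\sigma$ we have $2<\rho\leq p\leq q<\infty$ and $\rho<p_c$.
Assumption \eqref{eq:high} reads
$\|u_M\|_{L^p(I)}\leq AN^{-2/p}M^{\beta-d/p}$ for $M>N$. Interpolating with
\eqref{eq:fixed},
\[
\|u_M\|_{L^q_tL^\rho_x}\leq\|u_M\|_{L^p(I)}^{p/q}
\|u_M\|_{L^\infty_tL^2_x}^{1-p/q}\lesssim A^{p/q}N^{-2/q}M^{\beta-d/\rho}.
\]
The power of $M$ is negative because $\rho<p_c$. Hence, on $I$,
\begin{equation}\label{eq:tail}
\|u_{>N}\|_{L^q_tL^\rho_x}\lesssim A^{p/q}N^{\beta-\frac2q-\frac d\rho}.
\end{equation}
The next lemma is the reason for \eqref{eq:H1}.

\begin{lemma}\label{lem:exp}
If $\sigma$ is small, then for each pair in \eqref{eq:list},
\begin{equation}\label{eq:exp}
\frac bq+\frac mD>\frac1{p'}.
\end{equation}
Moreover $2(\frac1\rho-\frac1q)<\frac1p$.
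\end{lemma}

\begin{proof}
Let $s_0=\min(s,d/D)$. As $\sigma\to0$,
\[
\frac1\rho\to\frac12-\frac{s_0}d,\qquad\frac1q\to\frac{s_0}2,\qquad
\frac1{p'}\to\frac{d+4}{2D}.
\]
In the limit, the three cases of \eqref{eq:exp} become
\[
(1+a)Ds_0>d+4,\qquad Ds_0+2a_1\min(s,1)>d,\qquad Ds_0+s>d.
\]
If $s_0=d/D$, they all follow from $s>0$, that is, from $ad>4$. Suppose that
$s_0=s\leq d/D$. Then the first and third inequalities are \eqref{eq:H1}. The
second follows from the third if $a\geq1$. If $a<1$, it follows from the first,
because
\[
Ds+2as=Ds+ad-4\geq(1+a)Ds-4.
\]
Finally, $2(\frac1\rho-\frac1q)\to1-Ds_0/d$. Since $s_0>d/(d+3)$, this limit is
less than $1/(d+3)$, and hence less than $1/p_0$.
\end{proof}

Fix a pair $(b,m)$ from \eqref{eq:list}, and suppose first that $b\leq\rho$. Put
\[
\frac1\ell=\max\Big\{0,\ \frac1{p'}-\frac bq\Big\},\qquad
\frac1{\tilde q}=1-\frac bq-\frac1\ell,\qquad
\frac1{\tilde\rho}=1-\frac b\rho-\frac1\ell.
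\]
Clearly $1/\tilde\rho\leq1/\tilde q\leq1/p$. If $\ell=\infty$, then
$1/\tilde\rho\geq0$, and \eqref{eq:theta} holds trivially since $\theta\leq1$.
If $\ell<\infty$, then \eqref{eq:exp} gives $m\ell>D$, so \eqref{eq:theta} holds
again. In that case $m>0$, hence $b\leq2$, and
\[
\frac1{\tilde\rho}=\frac1p-b\Big(\frac1\rho-\frac1q\Big)>0
\]
by Lemma \ref{lem:exp}. In both cases $p\leq\tilde q\leq\tilde\rho\leq\infty$.
Lemma \ref{lem:Y}(c) and Bernstein's inequality therefore give
\[
\|g\|_{L^{\tilde q}_tL^{\tilde\rho}_x}\lesssim
N^{\frac d2-\frac2{\tilde q}-\frac d{\tilde\rho}}\|g\|_Y.
\]
By the inequalities of H\"older and Minkowski, \eqref{eq:theta} and
\eqref{eq:tail},
\begin{equation}\label{eq:final}
\begin{aligned}
\iint G_{b,m}|g|&\lesssim N^{\beta(1+a-b)}\|\theta^m\|_{L^\ell(I)}
\|u_{>N}\|_{L^q_tL^\rho_x}^b\|g\|_{L^{\tilde q}_tL^{\tilde\rho}_x}\\
&\lesssim A^{p(\frac1\ell+\frac bq)}N^{\beta+2-D+\frac d2}\|g\|_Y
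\leq A^{p-1}N^{-s}\|g\|_Y.
\end{aligned}
\end{equation}

Suppose now that $b>\rho$. Then $b=1+a$. By \eqref{eq:pc},
$1/b>1/p_c+\sigma$ for small $\sigma$, so $\rho=p<b<p_c$. We interpolate
\eqref{eq:high} with the $L^\infty_{t,x}$ bound in \eqref{eq:fixed}. This proves
\eqref{eq:tail} with $(q,\rho)$ replaced by $(b,b)$. With this replacement,
\eqref{eq:final} holds for $\ell=\tilde q=\tilde\rho=\infty$.

This completes the proof of Proposition \ref{prop:R}, and with it the proofs of
Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:weak}. \qed

\appendix

\section{The Cubic NLS on $\T^2$}\label{sec:T2}

In two dimensions the threshold is set by the embedding $H^{1/3}\subset L^3$
and not by scaling. The induction works here with intervals of length
$\lambda N^{-4/3}$.

\begin{theorem}\label{thm:T2}
Let $\T^2$ be a rectangular torus and $F(z)=\pm|z|^2z$. Two weak solutions of
$i\partial_tu=-\Delta u+F(u)$ in $L^\infty([0,T];H^{1/3}(\T^2))$ with the same
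initial value coincide.
\end{theorem}

\begin{proof}
Constants may depend on the $L^\infty_tH^{1/3}_x$ norms of the two solutions
$u,v$. Let $\epsilon=1/100$ and $|I|\leq1$. Lemma \ref{lem:Y}(c) with
$1-4/q=\epsilon$, followed by H\"older's inequality, gives
\begin{equation}\label{eq:L4}
\|P_Qw\|_{L^4(I)}\lesssim|I|^{\epsilon/4}R^\epsilon\|P_Qw\|_{Y(I)}
\end{equation}
for cubes $Q$ of side $O(R)$. Let $N_1\geq\dots\geq N_4$, and let each
$\tilde w^j$ be $w^j$ or its conjugate. Decomposing the first two factors into
cubes of side $N_3$, we obtain the familiar estimate
\begin{equation}\label{eq:quad}
\Big|\iint_{I\times\T^2}\prod_{j=1}^4\tilde w^j_{N_j}\Big|\lesssim
|I|^\epsilon N_3^{4\epsilon}\prod_{j=1}^4\|w^j_{N_j}\|_{Y(I)}.
\end{equation}
The integral vanishes unless $N_1\sim N_2$.

Fix a compact interval $J\subset[0,T]$ with $|J|\leq1$, and define
\[
B(\lambda)=\sup_N\ \sup_{\substack{I\subset J\\|I|\leq\lambda N^{-4/3}}}
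N^{1/3}\|u_N\|_{Y(I)}.
\]
Since $\|P_NF(u)\|_{L^2_x}\lesssim N\|u\|_{L^3_x}^3\lesssim N$, Lemma
\ref{lem:Y}(a),(b) give $B(1)\lesssim1$. Also $B(2\lambda)\leq2B(\lambda)$. We
claim that, uniformly in $\lambda$,
\begin{equation}\label{eq:boot2}
B(\lambda)\lesssim1+|J|^\epsilon B(\lambda)^3.
\end{equation}

Write $B=B(\lambda)$. Fix $N$, an interval $I\subset J$ with
$|I|\leq\lambda N^{-4/3}$, and a test function $g$ on $I$ with $\|g\|_Y\leq1$.
By Lemma \ref{lem:Y}(b), it suffices to bound $\iint F(u)\bar g_N$ by
$O(|J|^\epsilon B^3N^{-1/3})$. Expand $F(u)$ using $u=u_{\leq N}+u_{>N}$.

In the terms with at most one factor $u_{>N}$, only frequencies
$M_1\geq M_2\geq M_3$ with $M_1\sim N$ contribute. For these,
$\|u_{M_j}\|_{Y(I)}\lesssim BM_j^{-1/3}$. So \eqref{eq:quad} gives the bound
\[
|J|^\epsilon B^3\sum M_2^{4\epsilon}(M_1M_2M_3)^{-1/3}
\lesssim|J|^\epsilon B^3N^{-1/3}.
\]

For $M>N$, divide $I$ into $O((M/N)^{4/3})$ intervals of length at most
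$\lambda M^{-4/3}$. Then \eqref{eq:L4} gives
$\|u_M\|_{L^4(I)}\lesssim BN^{-1/3}M^\epsilon$. Since also
$\|u_M\|_{L^\infty_tL^2_x}\lesssim BM^{-1/3}$, we have on $I$
\[
\|u_{>N}\|_{L^6_tL^3_x}\leq\sum_{M>N}\|u_M\|_{L^4(I)}^{2/3}
\|u_M\|_{L^\infty_tL^2_x}^{1/3}\lesssim BN^{-\frac13+\epsilon}.
\]
Bernstein's inequality and \eqref{eq:L4} also give
\[
\|u_{\leq N}\|_{L^4_tL^{12}_x}\lesssim BN^\epsilon,\qquad
\|g_N\|_{L^4(I)}\lesssim N^\epsilon,\qquad
\|g_N\|_{L^4_tL^\infty_x}\lesssim N^{\frac12+\epsilon}.
\]
By H\"older's inequality, the remaining terms satisfy
\begin{align*}
\iint|u_{>N}|^2|u_{\leq N}||g_N|&\lesssim|J|^{1/6}B^3N^{-\frac23+4\epsilon},\\
\iint|u_{>N}|^3|g_N|&\lesssim|J|^{1/4}B^3N^{-\frac12+4\epsilon}.
\end{align*}
This proves \eqref{eq:boot2}. If $|J|$ is small, the doubling argument of
\S\ref{sec:setup} shows that $B(\lambda)\lesssim1$ for all $\lambda$. Hence
$\|u_N\|_{Y(J)}\lesssim N^{-1/3}$, and likewise for $v$. In particular the
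Littlewood-Paley series of $u$ and $v$ converge in $Y(J)$ and in $L^4(J)$.

Suppose that $w=u-v$ vanishes at the left endpoint of $J$. The difference
$F(u)-F(v)$ is a sum of products of $w$ with two factors from $\{u,v\}$, up to
conjugation. Pair it with a test function $g$ on $J$, and decompose into
$w_N$, $g_{N'}$ and pieces of the other two factors at frequencies
$M_1\geq M_2$. The third largest frequency is at most $M_1$, and either
$N\sim N'$ or $N,N'\lesssim M_1$. By \eqref{eq:quad}, Cauchy-Schwarz and Lemma
\ref{lem:Y}(b),
\[
\|w\|_{Y(J)}\lesssim|J|^\epsilon\sum_{M_1\geq M_2}
\frac{M_1^{4\epsilon}\log(2M_1)}{(M_1M_2)^{1/3}}\,\|w\|_{Y(J)}
\lesssim|J|^\epsilon\|w\|_{Y(J)}.
\]
So $w=0$ on $J$ if $|J|$ is small. The permitted length depends only on the
norms of $u$ and $v$, and finitely many steps cover $[0,T]$.
\end{proof}

\end{document}
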